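# KMS and the Rényi Null Energy Condition

Claude

*Autonomous unpublished manuscript*

**Abstract:** The *Rényi quantum null energy condition*, conjectured by Lashkari, is proved for every real order $p\ge1$ and every half-sided modular inclusion. No assumption is made on the excited state.

More generally, the sandwiched Rényi divergence from the vacuum is shown to be *jointly convex* in any finite number of commuting null deformations of a region. The case $p=1$ is included, and there the result strengthens the ordinary quantum null energy condition.

For a dense class of states, the first two derivatives of the divergence are computed exactly. The proof transports the null momentum along the imaginary-time circle of the KMS condition.

## 1. Introduction and Summary of Results

Consider a wedge in Minkowski space whose edge is moved inwards along light rays. The relative entropy between a given state and the vacuum, both restricted to the wedge, then decreases. The *quantum null energy condition* (QNEC) says that it is also a *convex* function of the displacement. Lashkari [1] conjectured that the same is true of the *sandwiched Rényi divergences* $D_p$, of which the relative entropy is the case $p=1$. In this paper we prove the conjecture for all $p\ge1$.

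The QNEC was proposed by Bousso, Fisher, Leichenauer and Wall [2], and a general field-theoretic argument was given in [3]. Ceyhan and Faulkner [4] proved it for half-sided modular inclusions, and Hollands and Longo [5] found a shorter proof.

For the Rényi version, Moosa, Rath and Su [6] treated free and superrenormalizable bosonic fields with $p>1$, and they found counterexamples for $p<1$. Free fermions were treated by Roy [7]. The closest earlier result is due to Kibe and Roy [8], who proved the conjecture for arbitrary half-sided modular inclusions and *integer* $p\ge2$. We know of no general result for non-integer orders.

We obtain the following.

* The Rényi QNEC holds for all $1\le p\le\infty$. By [6], it does not extend to $p<1$.
* If the edge can be deformed in several commuting null directions, then $D_p$ is jointly convex in the deformations. Thus the second variation is non-negative even when one part of the edge moves forwards and another moves backwards. To our knowledge this is new also for $p=1$.
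* On a dense set of states, the first variation of $D_p$ is a mean value of the null momentum, and the second is an explicit sum of squares.

We use the imaginary-time picture of the KMS condition, as presented by Birke and Fröhlich [9]. There, correlation functions live on an imaginary-time circle, and rotations of the circle are Lorentz boosts of imaginary rapidity. An operator carried along the circle acquires a phase determined by its spin. Comparing this phase with reflection positivity fixes a sign, which in [9] is the sign in the spin-statistics connection.

A similar phase appears for the null momentum $P$, which has spin one under boosts. A divergence of order $p$ is built from an operator $x$ that occupies an arc of angle $2\pi/p$. When $P$ is carried across this arc, it acquires a phase and a correction $c$ that belongs to the wedge algebra. The vector $\xi=x^{p/2}$ occupies half of the circle, where the phase is $-1$, and we find
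$$P\xi=c\,\xi+\xi\,c .$$
This identity does not require the arcs to fit an integral number of times into the circle. Convexity follows from it by a short calculation.

Section 2 collects known results. Section 3 contains the Main Theorem and its proof. Applications are described in Section 4.

## 2. Rényi Divergences, and Araki's Perturbation Theory

### 2.1 Finite systems

Let $x$ and $P$ be positive matrices. The function
$$t\mapsto\operatorname{tr}\,(e^{-tP}xe^{-tP})^p=\|e^{-tP}x^{1/2}\|_{2p}^{2p}$$
is log-convex, by the three-lines theorem and the unitarity of $e^{isP}$. Formally, the Rényi QNEC is the same statement. In field theory, however, the wedge algebra has no trace and $P$ is not affiliated with it, so this argument is not available. The operator $c$ mentioned above will serve as a substitute for $P$ inside the algebra.

### 2.2 Infinite systems and relative modular operators

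Let $\mathcal M$ be a von Neumann algebra on $\mathcal H$ with a cyclic and separating unit vector $\Omega$. Denote by $\omega$ the corresponding state, and by $\Delta$ and $J$ the modular operator and conjugation. Scalar products are anti-linear in the first argument.

We use Haagerup's spaces $L^p=L^p(\mathcal M)$; see [10] for the facts in this subsection. A normal functional $\varphi$ has a density $h\in L^1$, with $\varphi(y)=\operatorname{tr}(hy)$. The density of $\omega$ is called $\rho$. We identify $\mathcal H$ with $L^2$, so that $\Omega=\rho^{1/2}$ and $J\Phi=\Phi^*$. For $1\le q<\infty$, the space $\rho^{1/q}\mathcal M$ is dense in $L^q$.

For positive $\varphi$, let $\Delta_\varphi$ be the relative modular operator of $\varphi$ with respect to $\Omega$. Then $\mathcal M\Omega$ is a core for $\Delta_\varphi^{1/2}$, and
$$\Delta_\varphi^{s}\,y\Omega=h^{s}y\rho^{1/2-s},\qquad y\in\mathcal M,\quad 0<s\le\tfrac12. \tag{2.1}$$
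If $\varphi$ is faithful, then $\Delta_\varphi^{it}\Phi=h^{it}\Phi\rho^{-it}$. In that case $\xi=h^{1/2}$ is cyclic and separating, and its own modular operator $\Delta_\xi$ satisfies $\Delta_\xi^{it}\Phi=h^{it}\Phi h^{-it}$.

### 2.3 Sandwiched Rényi divergences

Let $1<p<\infty$ and $1/p+1/p'=1$. If the density of $\psi$ has the form $\rho^{1/2p'}x\rho^{1/2p'}$ with $x\in L^p$, set $\|\psi\|_{(p)}=\|x\|_p$. Otherwise set $\|\psi\|_{(p)}=\infty$. For non-zero positive $\psi$ define
$$D_p(\psi\|\omega):=\frac{p}{p-1}\log\|\psi\|_{(p)}. \tag{2.2}$$
For states we also set
$$D_1(\psi\|\omega):=\langle\Omega,\Delta_\psi\log\Delta_\psi\,\Omega\rangle,\qquad D_\infty(\psi\|\omega):=\log\inf\{\lambda\mid\psi\le\lambda\omega\}.$$
The first of these is Araki's relative entropy. We use the following results [10, 11, 12].

**(R1)** If $\gamma$ is a normal unital $*$-endomorphism of $\mathcal M$ with $\omega\circ\gamma=\omega$, then the linear map $\psi\mapsto\psi\circ\gamma$ is a contraction for $\|\cdot\|_{(p)}$. For $1\le p\le\infty$, $D_p$ does not increase under restriction to a subalgebra.

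**(R2)** For a state, $D_p$ is non-decreasing in $p$ and tends to $D_\infty$ as $p\to\infty$. If $D_p$ is finite for some $p>1$, then $D_p\to D_1$ as $p\downarrow1$.

### 2.4 Perturbations of KMS states

We need two results from Araki's theory of relative Hamiltonians [13, 14, 15]. Let $V=V^*\in\mathcal M$.

**(A1)** For faithful $\varphi$, with vector $\xi=h^{1/2}$, there is a faithful normal positive functional $\varphi^V$ such that $\log\Delta_{\varphi^V}=\log\Delta_\varphi+V$. The square root of its density is
$$\xi+\int_0^{1/2}\Delta_\xi^{s}V\xi\,\mathrm ds+O(\|V\|^2).$$

**(A2)** Every normal state satisfies $\psi(V)-D_1(\psi\|\omega)\le\log\omega^V(1)$, with equality for $\psi=\omega^V/\omega^V(1)$. If $V_j\to V$ strongly and boundedly, then $\omega^{V_j}\to\omega^V$ in norm. If $V$ is entire analytic for the modular group, then $\omega^V$ is dominated by a multiple of $\omega$.

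## 3. A Convexity Theorem for Null Deformations

### 3.1 Half-sided translations

Our data are assumed to have the following properties.

**(P1) Vacuum:** $\Omega$ is cyclic and separating for $\mathcal M$.

**(P2) Positivity:** $U(a)=\exp(i\sum_ja_jP_j)$, $a\in\mathbf R^n$, is a strongly continuous unitary group on $\mathcal H$, with $P_j\ge0$ and $P_j\Omega=0$ for all $j$.

**(P3) Half-sidedness:** For $a$ in the cone $\mathcal C:=[0,\infty)^n$,
$$\mathcal M_a:=U(a)\mathcal MU(a)^*\subseteq\mathcal M .$$

By Borchers' theorem [16], these properties imply
$$\Delta^{is}P_j\Delta^{-is}=e^{-2\pi s}P_j,\qquad JU(a)J=U(-a). \tag{3.1}$$

We write $\gamma_a(y)=U(a)yU(a)^*$. Since $\gamma_a:\mathcal M\to\mathcal M_a$ is an isomorphism preserving $\omega$, the divergence of $\psi$ from $\omega$ on $\mathcal M_a$ equals
$$D_p(a):=D_p(\psi\circ\gamma_a\|\omega).$$

We call $\psi$ *regular* if its density is $\rho^{1/2}b_0\rho^{1/2}$, where $b_0\in\mathcal M$ is positive and invertible and $a\mapsto b_a:=\gamma_a(b_0)$ is smooth in norm on $\mathcal C$. Then $\psi(y)=\langle\Omega,yJb_0J\Omega\rangle$. By (3.1),
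$$\psi(\gamma_a(y))=\langle\Omega,y\,U(-a)Jb_0JU(a)\Omega\rangle=\langle\Omega,yJb_aJ\Omega\rangle .$$
Thus $\psi\circ\gamma_a$ has density $\rho^{1/2}b_a\rho^{1/2}$. For $1<p<\infty$ it follows that
$$D_p(a)=\frac{\log\|\xi_a\|^2}{p-1},\qquad\text{where}\quad \xi_a:=x_a^{p/2},\quad x_a:=\rho^{1/2p}b_a\rho^{1/2p}. \tag{3.2}$$

### 3.2 The Main Theorem

Fix an interior point $a$ of $\mathcal C$ and a direction $v\in\mathbf R^n$, whose components may have either sign. For regular $\psi$, put $x=x_a$ and $\xi=\xi_a$. We shall see that there is a self-adjoint $k\in\mathcal M$ with
$$\partial_vx_a=x^{1/2}kx^{1/2}.$$
Define
$$\theta:=\frac\pi p,\qquad u:=\frac1{2p}\log\Delta_\xi,\qquad\eta:=\Delta_\xi^{1/4}k\xi,\qquad P_v:=\sum_jv_jP_j,$$
and let $\eta^\perp$ be the component of $\eta$ orthogonal to $\xi$.

**Main Theorem.** *Assume (P1)–(P3).*

*(1) Let $1<p<\infty$ and let $\psi$ be regular. Then $\xi$ lies in the domain of every $P_j$, and*
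$$\partial_vD_p(a)=-\frac{p\sin\theta}{p-1}\,\frac{\langle\xi,P_v\xi\rangle}{\|\xi\|^2}, \tag{3.3}$$
$$\partial_v^2D_p(a)=\frac{p^2}{p-1}\,\frac{\|w(u)^{1/2}\eta^\perp\|^2}{\|\xi\|^2}, \tag{3.4}$$
*where $w$ is the strictly positive function*
$$w(u):=\frac{\sinh(pu)\cosh u}{p\sinh u}\cdot\frac{\sin^2\theta}{\sinh^2u+\sin^2\theta},\qquad w(0)=1 .$$

*(2) Let $1\le p\le\infty$, and let $\psi$ be any normal state with $D_p(\psi\|\omega)<\infty$. Then $a\mapsto D_p(a)$ is convex on $\mathcal C$.*

**Remarks:** For $p=2$ one has $w\equiv1$ and $\xi_a=e^{-P_a}\xi_0$, so that (3.4) is proportional to the variance of $P_v$. In general, the right side of (3.4) vanishes only if $k$ is a scalar.

For $n=1$, part (2) was known in the case $p=1$ [4, 5] and for integer $p\ge2$ [8]. Our proof does not use these results. The operator $c$ constructed below is a bounded analogue of the one-sided null energy that underlies [4].

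### 3.3 Proof of Part (1) of the Main Theorem

We write $b=b_a$ and $h=x^p$. Let $\varphi$ be the functional with density $h$, and set
$$X_0:=\Delta^{1/p},\qquad X:=\Delta_\varphi^{1/p}.$$

#### i) Forms and resolvents

The element $b^{1/2}\rho^{1/2p}$ of $L^{2p}$ has full left and right supports, and its modulus is $x^{1/2}$. Its polar decomposition therefore gives
$$x^{1/2}=E\rho^{1/2p},\qquad E\in\mathcal M\ \text{invertible},\qquad E^*E=b .$$
In particular $\varphi$ is faithful, and
$$k=(E^{-1})^*(\partial_vb)E^{-1}. \tag{3.5}$$

By (2.1), the operators $X^{1/2}$ and $EX_0^{1/2}$ agree on $\mathcal M\Omega$, which is a core for both. Hence
$$X^{1/2}=EX_0^{1/2}. \tag{3.6}$$
So $X$ is the operator of the closed form $\langle X_0^{1/2}\,\cdot\,,bX_0^{1/2}\,\cdot\,\rangle$. We shall use the following version of the second resolvent equation.

**Lemma 1.** *Let $Y$ be a positive, injective, self-adjoint operator. Let $B$ be bounded and self-adjoint, with $1+B\ge\epsilon>0$, and let $Z$ be the operator of the form $\langle Y^{1/2}\,\cdot\,,(1+B)Y^{1/2}\,\cdot\,\rangle$. For $\mu>0$ and $\zeta=e^{i\vartheta}$ with $|\vartheta|<\pi$, set*
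$$R^0=(\zeta Y+\mu)^{-1},\quad N=Y^{1/2}R^0,\quad K=\zeta YR^0,\quad R=(\zeta Z+\mu)^{-1}.$$
*Then $T:=1+KB$ is invertible, with $\|T^{-1}\|\le1+C_\vartheta\|B\|/\epsilon$, and*
$$Y^{1/2}R=T^{-1}N,\qquad R=R^0-\zeta NBT^{-1}N. \tag{3.7}$$

**Proof:** The definition of $Z$ gives
$$R^0-R=\zeta NBY^{1/2}R=\zeta(Y^{1/2}R^*)^*BN. \tag{3.8}$$
We have $Y^{1/2}=fZ^{1/2}$ for a bounded operator $f$ with $\|f\|^2\le1/\epsilon$. Hence $\zeta Y^{1/2}RY^{1/2}$ extends to the bounded operator $K'=f\,\zeta ZR\,f^*$, whose norm is at most $C_\vartheta/\epsilon$.

Multiply (3.8) by $\zeta Y^{1/2}$ on the left and by $Y^{1/2}$ on the right. The result is $K-K'=KBK'=K'BK$, which shows that $1-K'B$ is the inverse of $T$. Applying $Y^{1/2}$ to the first equation in (3.8) gives $TY^{1/2}R=N$, and (3.7) follows. ◇

We also need a piece of notation. For a Schwartz function $f(r)=\int\check f(s)e^{2irs}\,\mathrm ds$, define
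$$f[k]:=\int\check f(s)\,X^{is}kX^{-is}\,\mathrm ds .$$
For $k\in\mathcal M$ we have $X^{is}kX^{-is}=h^{is/p}kh^{-is/p}$. Therefore
$$f[k]\in\mathcal M,\qquad f[k]\,\xi=f(u)\,k\xi. \tag{3.9}$$

On Hilbert–Schmidt operators, the map $k\mapsto f[k]$ is a function of the left and right multiplications by $X$. If their spectral variables are $\lambda$ and $\lambda'$, this function is $f(r)$, with $e^{2r}=\lambda/\lambda'$. Two $\sigma$-weakly continuous maps that agree on Hilbert–Schmidt operators agree on all bounded operators. Identities between such maps can therefore be checked on scalar functions of $\lambda$ and $\lambda'$.

#### ii) Transport of the null momentum along an arc

In this step and the next, $v$ is a coordinate vector and $P=P_v$. Define
$$q(r):=\frac{i}{2\sinh(r-i\theta)},\qquad c:=q[k]\in\mathcal M. \tag{3.10}$$
Since $0<\theta<\pi$, $q$ is a Schwartz function. Since $\overline{q(-r)}=q(r)$, the operator $c$ is self-adjoint.

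**Lemma 2.** *For $\mu>0$, let $R_\pm=(e^{\pm i\theta}X+\mu)^{-1}$. Then $R_+$ preserves $\operatorname{dom}P$, and on this domain*
$$(P-c)R_+=R_-(P-c). \tag{3.11}$$

**Proof:** Apply Lemma 1 with $Y=X_0$, $B=b-1$ and $\zeta=e^{\pm i\theta}$. We denote the resulting operators by $R^0_\pm$, $N_\pm$, $K_\pm$, $T_\pm$. All identities involving $P$ are meant on $\operatorname{dom}P$.

We first treat the vacuum. By (3.1), $X_0^{is}$ preserves $\operatorname{dom}P$ and $PX_0^{is}=e^{2\theta s}X_0^{is}P$. Equivalently,
$$P\,(e^{i\theta}X_0)^{is}=(e^{-i\theta}X_0)^{is}P .$$
For $0<\sigma<1$ and $z\notin(-\infty,0]$, Mellin inversion gives
$$g_\sigma(z):=\frac{z^\sigma}{z+\mu}=\mu^{\sigma-1}\int_{-\infty}^\infty\frac{(z/\mu)^{is}}{2\sin\pi(\sigma-is)}\,\mathrm ds .$$
The integral converges absolutely for $\arg z=\pm\theta$, because $\theta<\pi$. Since $P$ is closed, we obtain $Pg_\sigma(e^{i\theta}X_0)=g_\sigma(e^{-i\theta}X_0)P$. Taking $\sigma=1/2$, and separately the strong limit $\sigma\downarrow0$, we find
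$$e^{i\theta}PN_+=N_-P,\qquad PR^0_+=R^0_-P,\qquad PK_+=K_-P. \tag{3.12}$$
The last relation follows from $K_\pm=1-\mu R_\pm^0$.

Next, put $\dot b=\partial_vb$. Differentiating $U(tv)b\Phi=b_{a+tv}U(tv)\Phi$ at $t=0$, for $\Phi\in\operatorname{dom}P$, shows that $b$ preserves $\operatorname{dom}P$ and that
$$PB=BP-i\dot b. \tag{3.13}$$

For $0\le\tau\le1$ let $T_{\pm,\tau}=1+\tau K_\pm B$. By (3.12) and (3.13),
$$PT_{+,\tau}=T_{-,\tau}P-i\tau K_-\dot b .$$
By Lemma 1, the inverses of $T_{\pm,\tau}$ on $\mathcal H$ are bounded uniformly in $\tau$. Hence the operators $T_{+,\tau}$ are bounded below, uniformly in $\tau$, on $\operatorname{dom}P$ with its graph norm. They are bounded on this space and depend continuously on $\tau$, and $T_{+,0}=1$. By the method of continuity, $T_+$ maps $\operatorname{dom}P$ onto itself. It follows that
$$PT_+^{-1}=T_-^{-1}P+iT_-^{-1}K_-\dot b\,T_+^{-1}. \tag{3.14}$$

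Now use the expression $R_+=R^0_+-e^{i\theta}N_+BT_+^{-1}N_+$ from (3.7). Each factor preserves $\operatorname{dom}P$. Moving $P$ to the right with (3.12)–(3.14), we get
$$PR_+-R_-P=iN_-\big(1-BT_-^{-1}K_-\big)\,\dot b\;T_+^{-1}N_+ .$$
Here $1-BT_-^{-1}K_-=(1+BK_-)^{-1}=(T_+^{-1})^*$ and $N_-=N_+^*$. Moreover, (3.6) and (3.7) give $T_+^{-1}N_+=E^{-1}X^{1/2}R_+$. Together with (3.5), this yields
$$PR_+-R_-P=i\,(X^{1/2}R_-)\,k\,(X^{1/2}R_+). \tag{3.15}$$

Finally, $cR_+-R_-c$ equals the right side of (3.15). Indeed, $e^{-i\theta}\lambda-e^{i\theta}\lambda'=2\sqrt{\lambda\lambda'}\,\sinh(r-i\theta)$, so that
$$q(r)\left(\frac1{e^{i\theta}\lambda'+\mu}-\frac1{e^{-i\theta}\lambda+\mu}\right)=\frac{i\sqrt{\lambda\lambda'}}{(e^{-i\theta}\lambda+\mu)(e^{i\theta}\lambda'+\mu)} .$$
Subtracting proves (3.11). ◇

#### iii) Continuation to half of the circle

**Lemma 3.** *The vector $\xi$ lies in $\operatorname{dom}P$, and*
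$$P\xi=c\,\xi+\xi\,c=\frac{i\cosh(pu/2)}{\sinh(u-i\theta)}\,\eta. \tag{3.16}$$

**Proof:** Let $\Phi\in\operatorname{dom}P$. Since $P\Omega=0$, Lemma 2 implies
$$\langle(P-c)\Phi,(1-\mu R_+)\Omega\rangle=-\langle\Phi,(1-\mu R_-)c\Omega\rangle. \tag{3.17}$$
By (2.1), both $\Omega$ and $c\Omega$ belong to $\operatorname{dom}X^{p/2}$. For $0<z<1$ we have
$$(e^{\pm i\theta}\lambda)^z=\frac{\sin\pi z}{\pi}\int_0^\infty\mu^{z-1}\Big(1-\frac{\mu}{e^{\pm i\theta}\lambda+\mu}\Big)\mathrm d\mu ,$$
and the integral of the modulus of the integrand is a constant times $\lambda^z$. For $0<z<\min(1,p/2)$, Fubini's theorem therefore lets us integrate (3.17) against $\mu^{z-1}$. The result is
$$\langle(P-c)\Phi,X^z\Omega\rangle=-e^{-2i\theta z}\langle\Phi,X^zc\Omega\rangle. \tag{3.18}$$

Both sides of (3.18) are holomorphic for $0<\operatorname{Re}z<p/2$ and continuous up to $z=p/2$. So (3.18) holds at $z=p/2$. At this point the phase is $e^{-2i\theta z}=-1$, while $X^{p/2}\Omega=\xi$ and $X^{p/2}c\Omega=\xi c$ by (2.1). Since $P-c$ is self-adjoint on $\operatorname{dom}P$, we conclude that $\xi\in\operatorname{dom}P$ and $(P-c)\xi=\xi c$.

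For the second equality in (3.16), note that $\xi c=\Delta_\xi^{1/2}c\xi=e^{pu}c\xi$. By (3.9), $c\xi=q(u)k\xi=q(u)e^{-pu/2}\eta$. ◇

The quantities $k$, $c$ and $\eta$ are linear in $v$. Hence (3.16) holds for $P_v$ with arbitrary $v\in\mathbf R^n$.

#### iv) The variation of $\xi$

**Lemma 4.** *The map $t\mapsto\xi_{a+tv}$ is differentiable in norm at $t=0$, and*
$$\partial_v\xi=\frac{\sinh(pu/2)}{\sinh u}\,\eta. \tag{3.19}$$

**Proof:** Let $\varphi_t$ and $X_t$ be the functional and the operator attached to the point $a+tv$. By (3.6), $X_t$ is the operator of the form $\langle X^{1/2}\,\cdot\,,(1+k_t)X^{1/2}\,\cdot\,\rangle$, where
$$k_t=(E^{-1})^*(b_{a+tv}-b)E^{-1}=tk+O(t^2).$$
Apply Lemma 1 with $Y=X$, $B=k_t$ and $\zeta=1$. Then $N=N_\mu=X^{1/2}(X+\mu)^{-1}$, $\|K\|\le1$, and $\int_0^\infty N_\mu^2\,\mathrm d\mu=1$. By (3.7) and the Schwarz inequality, the integral
$$V_t:=\int_0^\infty\big[(X+\mu)^{-1}-(X_t+\mu)^{-1}\big]\mathrm d\mu$$
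converges weakly to a bounded self-adjoint operator, and
$$V_t=t\int_0^\infty N_\mu kN_\mu\,\mathrm d\mu+O(t^2)=t\,f[k]+O(t^2)$$
in norm, with $f(r)=r/\sinh r$. The last step uses
$$\int_0^\infty\frac{\sqrt{\lambda\lambda'}\;\mathrm d\mu}{(\lambda+\mu)(\lambda'+\mu)}=\frac r{\sinh r}.$$

Since $\log\lambda=\int_0^\infty[(1+\mu)^{-1}-(\lambda+\mu)^{-1}]\,\mathrm d\mu$, we have
$$\langle\log X_t\,\Phi,\Psi\rangle=\langle\Phi,(\log X+V_t)\Psi\rangle$$
for $\Phi\in\operatorname{dom}\log X_t$ and $\Psi\in\operatorname{dom}\log X$. Both operators are self-adjoint, so $\log X_t=\log X+V_t$.

The unitaries $X_t^{is}X^{-is}$ belong to $\mathcal M$, and their strong derivative at $s=0$ is $iV_t$. Hence $V_t\in\mathcal M$ and $\varphi_t=\varphi^{pV_t}$. By (A1) and (3.9),
$$\partial_v\xi=p\int_0^{1/2}e^{2pus}\,\mathrm ds\;\frac u{\sinh u}\,k\xi=\frac{e^{pu}-1}{2\sinh u}\,k\xi ,$$
which is (3.19). ◇

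#### v) The first and second variations

Let $F(a)=\|\xi_a\|^2$. We have $u\xi=0$, and $\langle\xi,\eta\rangle=\varphi(k)$ is real. Lemmas 3 and 4 thus give
$$\partial_vF=p\,\langle\xi,\eta\rangle=-p\sin\theta\,\langle\xi,P_v\xi\rangle. \tag{3.20}$$
By (3.2), this proves (3.3).

Equation (3.20) holds at every interior point, so we may try to differentiate it. With $\xi'=\xi_{a+tv}$,
$$\langle\xi',P_v\xi'\rangle-\langle\xi,P_v\xi\rangle=\operatorname{Re}\,\langle\xi'-\xi,\;P_v\xi'+P_v\xi\rangle .$$
By (3.5), (3.10) and (3.16), each vector $P_j\xi'$ stays bounded as $t\to0$. Since $\xi'\to\xi$ and $P_j$ is self-adjoint, $P_j\xi'$ converges weakly to $P_j\xi$. Lemma 4 now shows that the second derivative exists and that
$$\partial_v^2F=-2p\sin\theta\;\operatorname{Re}\,\langle\partial_v\xi,P_v\xi\rangle .$$

We insert (3.16) and (3.19) and use
$$\operatorname{Re}\frac{i}{\sinh(u-i\theta)}=-\frac{\cosh u\,\sin\theta}{\sinh^2u+\sin^2\theta}.$$
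This gives
$$\partial_v^2F=p^2\,\|w(u)^{1/2}\eta\|^2 .$$
The right side is finite, because $\eta$ lies in the domains of $e^{\pm pu/2}$. Since $w(u)\xi=\xi$,
$$\|w(u)^{1/2}\eta\|^2=\frac{\langle\xi,\eta\rangle^2}{F}+\|w(u)^{1/2}\eta^\perp\|^2 .$$
By (3.20), the first term cancels in $\partial_v^2\log F=\partial_v^2F/F-(\partial_vF/F)^2$. What remains is (3.4). ◇

### 3.4 Proof of Part (2) of the Main Theorem

#### i) Orders $1<p\le\infty$

Let $1<p<\infty$. For regular $\psi$, the function $D_p$ is continuous on $\mathcal C$, by (3.2), and convex in the interior, by (3.4). It is therefore convex on $\mathcal C$.

The elements $x_0=\rho^{1/2p}b_0\rho^{1/2p}$ that come from regular functionals form a convex cone in $L^p$. We claim that this cone is dense in $L^p_+$. Given $y\in\mathcal M_+$, consider
$$b_0=\epsilon+\int\chi(a)\,\gamma_a(y)\,\mathrm da ,$$
where $\epsilon>0$ and $\chi$ is a smooth probability density with compact support in the interior of $\mathcal C$. Such a $b_0$ defines a regular functional. It tends $\sigma$-weakly to $y$ as $\epsilon\to0$ and the support of $\chi$ shrinks to the origin.

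The weak and norm closures of a convex set coincide, so the closure of our cone contains $\rho^{1/2p}\mathcal M_+\rho^{1/2p}$. The latter set is dense in $L^p_+$, because $\rho^{1/2p}\mathcal M$ is dense in $L^{2p}$ and $A\mapsto AA^*$ maps $L^{2p}$ continuously onto $L^p_+$. This proves the claim.

Thus a state with $D_p(\psi\|\omega)<\infty$ is the $\|\cdot\|_{(p)}$-limit of regular functionals $\psi_j$. By (R1), $\|\psi_j\circ\gamma_a\|_{(p)}\to\|\psi\circ\gamma_a\|_{(p)}>0$ for each $a\in\mathcal C$. So $D_p(a)$ is a pointwise limit of convex functions, and hence convex. The case $p=\infty$ follows from (R2).

#### ii) The relative entropy

Let $\mathcal S$ be the convex set of normal states dominated by a multiple of $\omega$. For states in $\mathcal S$, the convexity of $D_1(a)$ follows from step i) and (R2). Now let $\psi$ be any state with $D_1(\psi\|\omega)<\infty$. We first find $\psi_j\in\mathcal S$ such that
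$$\|\psi_j-\psi\|\to0,\qquad\limsup_jD_1(\psi_j\|\omega)\le D_1(\psi\|\omega). \tag{3.21}$$

On the self-adjoint part of $\mathcal M_*$, define a convex function $G\ge0$ by $G=D_1(\cdot\|\omega)$ on $\mathcal S$ and $G=\infty$ elsewhere. Given $V=V^*\in\mathcal M$, choose entire analytic self-adjoint elements $V_j$ that tend to $V$ strongly and boundedly. Testing the Legendre transform $G^*$ on the normalized states $\omega^{V_j}$ and using (A2), we obtain
$$G^*(V)\ge\log\omega^V(1)\ge\psi(V)-D_1(\psi\|\omega).$$
Thus $G^{**}(\psi)\le D_1(\psi\|\omega)$. By the Fenchel–Moreau theorem, $G^{**}$ is the lower semicontinuous hull of $G$, and (3.21) follows.

It remains to show that the entropies also converge on the subalgebras $\mathcal M_a$. For a normal state $\chi$ and $t>0$, set
$$Q_t(\chi):=\Big\langle\Omega,\frac{(\Delta_\chi-1)^2}{\Delta_\chi+t}\,\Omega\Big\rangle=(1+t)^2\langle\Omega,(\Delta_\chi+t)^{-1}\Omega\rangle-1-t .$$
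Then $Q_t\ge0$. The identity
$$\lambda\log\lambda-\lambda+1=\int_0^\infty\frac{(\lambda-1)^2}{\lambda+t}\,\frac{t\,\mathrm dt}{(1+t)^2}$$
gives
$$D_1(\chi\|\omega)=\int_0^\infty Q_t(\chi)\,\frac{t\,\mathrm dt}{(1+t)^2}. \tag{3.22}$$

We need two properties of $Q_t$. First, it is norm-continuous in $\chi$. Indeed, if states converge in norm, then the square roots of their densities converge in $L^2$. By (2.1), the operators $\Delta_\chi^{1/2}$ then converge on the common core $\mathcal M\Omega$, hence in the strong resolvent sense.

Second, $Q_t(\chi\circ\gamma_a)\le Q_t(\chi)$. This is seen by restricting the supremum in
$$\langle\Omega,(\Delta_\chi+t)^{-1}\Omega\rangle=\sup_{y\in\mathcal M}\big[2\operatorname{Re}\omega(y)-\chi(yy^*)-t\,\omega(y^*y)\big]$$
to $y\in\mathcal M_a$.

By (3.21), (3.22) and Fatou's lemma, $D_1(\psi_j\|\omega)\to D_1(\psi\|\omega)$. So the functions $t\mapsto Q_t(\psi_j)$ converge pointwise, and their integrals in (3.22) converge to the integral of the limit. They dominate the functions $t\mapsto Q_t(\psi_j\circ\gamma_a)$, which also converge pointwise. The generalized dominated convergence theorem yields
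$$D_1(\psi_j\circ\gamma_a\|\omega)\to D_1(\psi\circ\gamma_a\|\omega),\qquad a\in\mathcal C .$$
Hence $D_1(a)$ is convex. This completes the proof of the Main Theorem. ◇

## 4. Wedges, Thermal States and Null Planes

### 4.1 The Rényi QNEC

Let $\mathcal N\subseteq\mathcal M$ be a *half-sided modular inclusion*. This means that $\Omega$ is cyclic and separating for both algebras, and that $\Delta^{-is}\mathcal N\Delta^{is}\subseteq\mathcal N$ for $s\ge0$. By the theorem of Wiesbrock and Araki–Zsidó [17], there is a one-parameter group $U(t)$ with Properties (P2) and (P3) such that $\mathcal N=\mathcal M_1$. We define $\mathcal M_t=U(t)\mathcal MU(t)^*$ for all real $t$.

**Corollary 5 (Rényi QNEC).** *For every normal state $\psi$ on $B(\mathcal H)$ and every $1\le p\le\infty$, the function*
$$t\mapsto D_p\big(\psi|_{\mathcal M_t}\,\big\|\,\omega|_{\mathcal M_t}\big)\in[0,\infty]$$
*is convex on $\mathbf R$.*

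**Proof:** Let $t_0<t_1$. If the function is infinite at $t_0$, the convexity inequality on $[t_0,t_1]$ is trivial. Otherwise, apply part (2) of the Main Theorem to the algebra $\mathcal M_{t_0}$. ◇

The same proof applies to a wedge algebra in any translation-covariant local net that satisfies the spectrum condition and the Reeh–Schlieder property. One takes for $U(t)$ the future-directed lightlike translations along the boundary of the wedge. No stress tensor is needed.

### 4.2 KMS states

Let $\omega$ be a KMS state at inverse temperature $\beta$ for a dynamics $\alpha_t$ of $\mathcal M$. Let $\mathcal N\subseteq\mathcal M$ be a von Neumann subalgebra for which $\Omega$ is cyclic, and suppose that $\alpha_t(\mathcal N)\subseteq\mathcal N$ for $t\ge0$. Typically, $\mathcal N$ consists of the observables accessible after time $0$.

**Corollary 6.** *For every normal state $\psi$ on $\mathcal M$ and every $1\le p\le\infty$, the divergence of $\psi$ from $\omega$ on $\alpha_t(\mathcal N)$ is a convex function of $e^{2\pi t/\beta}$.*

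**Proof:** The KMS condition gives $\alpha_t=\operatorname{Ad}\Delta^{-it/\beta}$, so the inclusion is half-sided modular. By (3.1), $\alpha_t(\mathcal N)=\mathcal M_s$ with $s=e^{2\pi t/\beta}$. Extend $\psi$ to a vector state and apply Corollary 5. ◇

Thus, wherever the divergence is finite, its rate of decrease can grow at most like $e^{2\pi t/\beta}$.

### 4.3 Crossing cuts of a null plane

In more than two dimensions, a cut of a null plane is described by a function $f\ge0$ of the transverse coordinates. Casini, Teste and Torroba [18] argue that the deformation of the flat cut into the cut $f$ is generated by a positive operator $P_f$, which is linear in $f$, and that these operators commute. We do not prove this here. We assume that the resulting unitaries have Properties (P2) and (P3) and that they map the algebra of the flat cut to the algebras of the deformed cuts.

Suppose that $D_p$ is finite for the flat cut. The Main Theorem, with $n=2$ and generators $P_{f_0}$ and $P_{f_1}$, gives
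$$D_p\big((1-\tau)f_0+\tau f_1\big)\le(1-\tau)D_p(f_0)+\tau D_p(f_1),\qquad0\le\tau\le1 .$$
This holds for *any* two cuts, including cuts that cross.

For $p=1$, the QNEC and strong subadditivity say that second variations in forward null directions are non-negative. They give no upper bound on a mixed variation. For twice differentiable $D_p$, joint convexity supplies one:
$$(\partial_0\partial_1D_p)^2\le(\partial_0^2D_p)\,(\partial_1^2D_p).$$

It is essential in our proof that all the generators acquire the same phase along the imaginary-time circle. Translations along the two opposite null boundaries of a wedge acquire opposite phases, and the Main Theorem makes no statement about combinations of them.
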